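# Stationary shocks in high-dimensional exclusion processes with fast lane changes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stability of shocks is studied for the nearest-neighbor asymmetric simple exclusion process on $\mathbb Z^d$, in which particles drift along one axis and jump symmetrically in the other directions. Bramson and Liggett asked whether every extremal stationary measure of a translation-invariant exclusion process is either a homogeneous product measure or a profile measure, with density tending to $0$ on one side and to $1$ on the other. This is known to be so in one dimension. The main result answers the question in the negative in every dimension $d\ge4$. For each $\rho\in(0,1/2)$, if the total rate of the transversal jumps exceeds a threshold independent of $d$, then there is a stationary measure in which densities $\rho$ and $1-\rho$ coexist across a localized interface. In particular, this holds in all sufficiently high dimensions when the symmetric part of the rates is isotropic. The analysis applies a weighted $\ell_1$ Lyapunov argument, resembling one for cooperative flow networks, together with a separation of time scales, to an infinite stochastic system.

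## 1. Introduction

The asymmetric exclusion process is a basic stochastic model of traffic and of driven transport, and the description of its stationary measures is one of the oldest problems about it [13]. At the macroscopic level, the densities $\rho<1/2$ and $1-\rho$ carry the same flow, so that free-flowing traffic can meet congested traffic across a shock that does not move. At the microscopic level, the fluctuations of the two phases keep displacing the shock. It is then unclear whether the shock corresponds to any stationary state of the particle system.

In one dimension it does not. Bramson, Liggett, and Mountford [4] proved that, for irreducible kernels with finite positive mean, every extremal stationary measure is either a homogeneous product measure or has limiting densities $0$ and $1$. Bramson and Liggett [3] began the study of higher dimensions, and asked whether there too every non-homogeneous extremal stationary measure is such a *profile measure* in some direction. The question is recalled as an open problem, labeled (BL2), in [2].

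This paper shows that the answer is negative for $d\ge4$. We regard $\mathbb Z^d$ as a road with lanes indexed by $\mathbb Z^{d-1}$. Particles drift along the lanes and change lane symmetrically. We prove that, if lane changes are frequent enough, the expected number of particles per lane found on the wrong side of an initially flat shock stays bounded on time average. Stationary shocks with intermediate densities follow. They are nonequilibrium counterparts of Dobrushin's interface states of the Ising model [6].

The proof combines three ideas. The first two pair cooperativity with a separation of time scales, as in the stability analysis of transportation networks by Como, Savla, Acemoglu, Dahleh, and Frazzoli [5].

- When local moves are cooperative and conserve mass, the $\ell_1$-distance from a reference equilibrium obeys a local balance law whose source term has a sign. In [5, Sect. 3.1] such balances are added up with weights that are monotone along the direction of travel. Here the reference is the equilibrium of maximal flow, and the monotone weight depends on the state: up to a noise term, it is the number of misplaced particles upstream.
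- The dynamics has two time scales. Treating lane changes as the fast one allows us to replace occupation variables by their averages over nearby lanes, with errors proportional to the number of misplaced particles.
- The displacement of the shock solves a heat equation across the lanes, forced by equilibrium flow fluctuations. Its solution is bounded when there are at least three transversal dimensions.

Two lines of earlier work are closest. The first concerns stationary measures and shocks of exclusion processes. Non-homogeneous stationary product measures on $\mathbb Z^d$ were found in [3], and all of them have limiting densities $0$ and $1$. Systems with finitely many lanes are studied in [2]. On a single lane, the shock is stationary as seen from a suitable moving point [8], but that point diffuses [7]. For the present model with $d=2$, simulations indicate that the width of the shock grows as $t^{1/4}$ [1]. We are not aware of an earlier construction of a stationary shock with intermediate densities for an irreducible translation-invariant exclusion process on $\mathbb Z^d$.

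The second line concerns conservation laws. Our local $\ell_1$ balance comes from the basic coupling [13, Ch. VIII], and is a microscopic form of Kruzhkov's entropy inequality [11], as used by Rezakhanlou [14]. Testing one balance law against the primitive of another is the mechanism behind compensated compactness [15]. The use of primitives and of a diffusing front position for deterministic planar shocks goes back to Goodman [9]. A hydrodynamic limit locates the shock at time $t$ only up to $o(t)$, whereas stationarity requires a bound of order one.

Section 2 describes the model and states the main result. Section 3 contains the proofs. Section 4 discusses what remains open.

We close this section with some notation. The Bernoulli product measure of density $r$ is denoted by $\nu_r$. Let $P$ be the transition operator of simple random walk on $\mathbb Z^m$, and let $h_s$ be the convolution kernel of $e^{-s(I-P)}$. For $f:\mathbb Z^m\to\mathbb R$, put
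$$Q(f):=\frac1{2m}\sum_{\{y,y'\}}(f(y)-f(y'))^2,$$
where the sum runs over nearest-neighbor pairs. For all $m\ge3$,
$$\sum_yh_s(y)^2=h_{2s}(0)=2\int_s^\infty Q(h_r)\,dr,\qquad h_s(0)\le Cs^{-3/2},\tag{1.1}$$
with $C$ independent of $m$. Indeed, $h_s(0)=(\mathbb E\,e^{-(s/m)(1-\cos\Theta)})^m$ for a uniform angle $\Theta$, and this is nonincreasing in $m$ by Jensen's inequality.

## 2. Model formulation and main result

We describe in turn the network, the dynamics, and the question to be answered.

### 2.1. Network characteristics

Let $m:=d-1$, and write sites as $(x,y)\in\mathbb Z\times\mathbb Z^m$. We call $x$ the *layer* and $y$ the *lane*. A configuration $\eta$ assigns an occupation $\eta_x(y)\in\{0,1\}$ to each site. A particle at $(x,y)$ attempts to jump to $(x+1,y)$ at rate $p$, to $(x-1,y)$ at rate $q$, and to each of its $2m$ neighbors in the same layer at rate $\kappa/(2m)$. Jumps to occupied sites are suppressed.

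**Assumption 1.** *The rates satisfy $p+q=1$, $p>q\ge0$, and $\kappa\ge1$.*

**Assumption 2.** *The dimension satisfies $d\ge4$.*

The condition $p+q=1$ only fixes the unit of time. The jump kernel is irreducible when $q>0$.

**Example 1.** If $\kappa=d-1$, the symmetric part of the rates equals $1/2$ on every link. This is the isotropic exclusion process driven by a field along the first axis.

### 2.2. Traffic dynamics

We construct the process from independent Poisson clocks. Each transversal link has a clock of rate $\kappa/(2m)$, whose rings exchange the occupations of its endpoints. Each longitudinal link has two clocks, of rates $p$ and $q$, whose rings sort the pair $(\eta_x(y),\eta_{x+1}(y))$ in increasing and decreasing order, respectively.

Every ring conserves mass. It is also cooperative, in that it preserves the sitewise order between configurations. As a consequence, it does not increase the $\ell_1$-distance between two configurations on its link.

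Let $\mathcal L$ be the generator and $D:=\kappa(I-P)$, acting on the lane variable. Conservation of mass reads
$$\mathcal L\eta_x=-D\eta_x+j^\eta_{x-1}-j^\eta_x,\qquad j^\eta_x:=p\eta_x-q\eta_{x+1}-(p-q)\eta_x\eta_{x+1}\in[-q,p].\tag{2.1}$$

Every $\nu_r$ is stationary [13, Ch. VIII] and has mean flow $(p-q)r(1-r)$. It is also ergodic in time. Indeed, an invariant function in $L^2(\nu_r)$ has zero Dirichlet form, so it is unchanged by finite permutations of the sites, and is constant by the Hewitt–Savage law.

### 2.3. Objective of the paper and main result

Fix $\rho\in(0,1/2)$, and define the step profile by $\rho_x:=\rho$ for $x\le0$ and $\rho_x:=1-\rho$ for $x\ge1$.

**Definition 2.1 (Stationary shock).** A *stationary $\rho$-shock* is a stationary measure that is invariant under translations of the lanes, and whose law seen from layer $x$ converges weakly to $\nu_\rho$ as $x\to-\infty$ and to $\nu_{1-\rho}$ as $x\to+\infty$.

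**Theorem 2.2.** *Let Assumptions 1 and 2 hold. There are finite constants $\kappa^*$ and $M$, depending only on $p$ and $\rho$, such that the following statements are true whenever $\kappa\ge\kappa^*$.*

(i) *The process started from the product measure with densities $\rho_x$ satisfies*
$$\frac1T\int_0^T\sum_{x\in\mathbb Z}\big|\mathbb E\,\eta_x(t,0)-\rho_x\big|\,dt\le M,\qquad\forall\,T\ge1.$$

(ii) *There is a stationary $\rho$-shock $\mu$ with $\sum_x|\mu(\eta_x(0)=1)-\rho_x|\le M$.*

(iii) *There is an extremal stationary measure whose one-site densities all lie in $[\rho,1-\rho]$ and, along every lane, tend to $\rho$ at $-\infty$ and to $1-\rho$ at $+\infty$.*

The measure in (iii) is not homogeneous, and it is not a profile measure in any direction. Thus the question of Bramson and Liggett has a negative answer in every dimension $d\ge4$, already for irreducible nearest-neighbor kernels. Since $\kappa^*$ does not depend on $d$, the theorem also covers Example 1 whenever $d\ge\max\{4,\kappa^*+1\}$.

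## 3. Proofs

We shall bound the number of misplaced particles by a fraction of itself plus a constant. The intermediate results use the following notation.

Using the same i.i.d. uniform variables, sample $\xi^-\le\xi^0\le\xi^+$ with laws $\nu_\rho$, $\nu_{1/2}$, and $\nu_{1-\rho}$. Let $\eta$ initially equal $\xi^-$ on the layers $x\le0$ and $\xi^+$ on the layers $x\ge1$. Run all four configurations with the same clocks, and keep the symbol $\mathcal L$ for the joint generator. Then $\xi^-\le\eta\le\xi^+$ at all times.

For $*\in\{-,0,+\}$, let $j^*$ be the flow of $\xi^*$ and $\omega^*:=\xi^*-\mathbb E\xi^*$. Put
$$a:=\eta-\xi^-,\qquad b:=\xi^+-\eta,\qquad J^a:=j^\eta-j^-,\qquad J^b:=j^+-j^\eta.$$
Both $a$ and $b$ are $\{0,1\}$-valued, and
$$|J^a_x|\le a_x+a_{x+1},\qquad|J^b_x|\le b_x+b_{x+1}.\tag{3.1}$$
The *misplaced* particles are the $a$-particles in layers $x\le0$ and the $b$-particles in layers $x\ge1$. Initially there are none.

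Reflecting $x\mapsto1-x$, exchanging particles with holes, and exchanging the roles of $\xi^-$ and $\xi^+$ preserves the law of the joint process. We call this the *mirror symmetry*. It exchanges $a$ and $b$. We also set
$$\delta:=1-2\rho,\qquad\beta:=\mathbb E\big[2j^0_x-j^-_x-j^+_x\big]=\tfrac12(p-q)\delta^2>0,$$
and note that $\mathbb Ej^-_x=\mathbb Ej^+_x$.

A *field* is an adapted process $F(t,y)$ obtained from the clocks and the initial variables by a rule that commutes with translations of the lanes. Fix $\lambda\in(0,1]$, and define
$$\langle F\rangle:=\lambda\int_0^\infty e^{-\lambda t}\,\mathbb EF(t,0)\,dt,\qquad\langle F,G\rangle:=\langle FG\rangle,\qquad\|F\|^2:=\langle F,F\rangle.$$
Convolutions with symmetric summable kernels are self-adjoint for this inner product, $D$ is nonnegative, and $\langle DF\rangle=0$. All fields below have moments growing at most polynomially in $t$. If $F$ vanishes at time $0$ and has drift $\dot F$, meaning that $F-\int_0^t\dot F$ is a martingale, then
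$$\langle\dot F\rangle=\lambda\langle F\rangle.\tag{3.2}$$

Our aim is to bound, uniformly in $\lambda$, the quantity
$$W:=\sum_{x\le0}u_x=\langle A_0\rangle,\qquad\text{where}\quad u_x:=\langle a_x\rangle,\quad A_x:=\sum_{z\le x}a_z.$$
Rings conserve the number of $a$-particles on their link, so these particles can be followed individually. When a ringing link holds two of them, we let both stay in place. Each changes layer at rate at most $2$, whence $\mathbb Ea_x(t,0)\le\min\{1,Ce^{4t-|x|}\}$ for $x\le0$. For fixed $\lambda$, therefore, $u_x$ decays exponentially as $x\to-\infty$. This makes $W$ finite and justifies the summations over layers below. In particular, (2.1) and (3.2) give, for $x\le0$,
$$\dot A_x=-DA_x-J^a_x,\qquad\langle J^a_x\rangle=-\lambda\langle A_x\rangle\le0.\tag{3.3}$$

Finally, let $\varepsilon\in(0,1]$, to be chosen in Sect. 3.5. By (1.1), we can pick $n=n(\varepsilon)\ge1$, independent of $d$, such that
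$$\chi:=h_{2n}(0)+\int_{2n}^\infty h_s(0)\,ds\le\frac{\varepsilon^4}{400}.$$
We write $\bar F:=h_n*F$ for the average of a field over nearby lanes, and we assume from now on that
$$\kappa\ge n/\varepsilon.\tag{3.4}$$
The letter $C$ denotes absolute constants, and $C'$ denotes constants depending only on $p$, $\rho$, and $\varepsilon$. Neither depends on $\lambda$, $\kappa$, or $d$.

### 3.1. Dissipation of the $\ell_1$-distance

We first record the local balance for the distance $\sigma:=|\eta-\xi^0|$ from the equilibrium of maximal flow. Subtracting $\sigma$ from its values in the two pure phases gives
$$e^a:=\xi^0-\xi^--\sigma,\qquad e^b:=\xi^+-\xi^0-\sigma,$$
which satisfy $|e^a|\le a$ and $|e^b|\le b$. Let $\mathcal L_x$ be the part of $\mathcal L$ due to the links between layers $x$ and $x+1$, and define the associated flows
$$I^a_x:=\tfrac12\mathcal L_x(e^a_{x+1}-e^a_x),\qquad I^b_x:=\tfrac12\mathcal L_x(e^b_{x+1}-e^b_x).$$

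**Lemma 3.1.** *There are fields $g_x$ with values in $[0,2]$ such that*
$$\mathcal Le^a_x=-De^a_x+I^a_{x-1}-I^a_x+g_x.\tag{3.5}$$
*Moreover,*
$$|I^a_x|\le2(a_x+a_{x+1}),\qquad|I^b_x|\le2(b_x+b_{x+1}),\qquad I^a_x-I^b_x=2j^0_x-j^-_x-j^+_x,\tag{3.6}$$
$$\sum_{x\le0}(|x|+1)\langle g_x\rangle\le6W+3.\tag{3.7}$$

*Proof.* Rings conserve the mass of each $\xi^*$ and do not increase $\ell_1$-distances. Hence
$$\gamma_x:=\tfrac12\mathcal L_x(e^a_x+e^a_{x+1})=-\tfrac12\mathcal L_x(\sigma_x+\sigma_{x+1})\in[0,1].$$
By definition, $\mathcal L_xe^a_x=-I^a_x+\gamma_x$ and $\mathcal L_{x-1}e^a_x=I^a_{x-1}+\gamma_{x-1}$. Transversal rings merely exchange values of $e^a_x$. This gives (3.5), with $g_x:=\gamma_{x-1}+\gamma_x$.

If $a$ vanishes at both ends of a link, then $e^a$ vanishes there before and after a ring. Since $|e^a|\le1$, the first bound in (3.6) follows. The second is proved in the same way. The identity follows from $e^a-e^b=2\xi^0-\xi^--\xi^+$.

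Summing (3.5) over the layers $z\le x\le0$, and using (3.1)–(3.3), we get
$$\sum_{z\le x}\langle g_z\rangle=\langle I^a_x\rangle+\lambda\sum_{z\le x}\langle e^a_z\rangle\le\langle I^a_x\rangle-\langle J^a_x\rangle\le3(u_x+u_{x+1}).$$
A further summation over $x\le0$ yields (3.7). ∎

### 3.2. Boundedness of the transversal heat flow

For a bounded field $F$, let
$$\mathcal SF(t):=\int_0^te^{-(t-s)D}F(s)\,ds,$$
so that $(\partial_t+D)\mathcal SF=F$. Put $\mathcal T:=\lambda-\partial_t+D$. Both operators commute with averaging over lanes.

**Lemma 3.2.** *One has $\lambda\|\mathcal SF\|\le2\|F\|$ and $\|\mathcal{TS}F\|\le4\|F\|$. If $G$ is a field with drift $\dot G$, then*
$$\langle\mathcal SF,\dot G+DG\rangle=\langle\mathcal{TS}F,G\rangle.\tag{3.8}$$

*Proof.* Let $R:=\mathcal SF$. By (3.2), $2\langle\partial_tR,DR\rangle=\lambda\langle R,DR\rangle\ge0$. Therefore $\|\partial_tR\|^2+\|DR\|^2\le\|F\|^2$. Also, $\lambda\|R\|^2=2\langle\partial_tR,R\rangle\le2\|F\|\|R\|$. These inequalities give both bounds.

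Since $R$ is absolutely continuous in time, $RG$ has drift $(\partial_tR)G+R\dot G$. Applying (3.2) to $RG$ gives (3.8). ∎

The next result controls the displacement of the shock caused by the fluctuations of the pure phases.

**Lemma 3.3.** *The fields $Z^*:=\mathcal S(j^*_0-\mathbb Ej^*_0)$ satisfy $\|Z^*\|\le C$.*

*Proof.* Drop the superscript, let $\hat\jmath:=j-\mathbb Ej$, fix $t$, and put $f_s:=h_{\kappa(t-s)}$. Then
$$Z(t,0)=\int_0^t\sum_yf_s(y)\hat\jmath_0(s,y)\,ds.$$
The times with $t-s\le1$ contribute at most $1$. Divide the others into the intervals $\mathcal I_L:=\{s\ge0:L\le t-s\le2L\}$, for $L=1,2,4,\dots$. By (1.1),
$$\sup_{s\in\mathcal I_L}\sum_yf_s(y)^2+\int_{\mathcal I_L}\kappa Q(f_s)\,ds\le CL^{-3/2}.$$

Let $\phi_x:=\max\{1-|x|/L,0\}$ for $x\le0$, and $\phi_x:=0$ for $x\ge1$. By (2.1), the process $X(s):=\sum_{x,y}\phi_xf_s(y)\omega_x(s,y)$ has drift
$$-\sum_yf_s(y)\hat\jmath_0(s,y)+\frac1L\sum_{x=-L}^{-1}\sum_yf_s(y)\hat\jmath_x(s,y).$$
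The contribution of $\mathcal I_L$ to $Z(t,0)$ is therefore a signed sum of three terms, which we bound in $L^2$.

- The increment of $X$ has norm at most $C(L\cdot L^{-3/2})^{1/2}$, because the configuration has a product law at each time.
- The second term of the drift has norm at most $C(L^{-1}L^{-3/2})^{1/2}$ at each time, because flows on disjoint links are independent. It is integrated over a time at most $L$.
- The martingale part of $X$ has predictable quadratic variation at most $\int_{\mathcal I_L}\big(L\kappa Q(f_s)+2\sum_yf_s(y)^2\big)ds\le CL^{-1/2}$.

Each term thus has norm at most $CL^{-1/4}$. This is summable over dyadic $L$, uniformly in $t$. ∎

For $x\le0$, we now split the number of misplaced particles upstream as
$$A_x=R_x+N_x,\qquad R_x:=-\mathcal SJ^a_x.$$
The field $R_x$ will be the weight in our Lyapunov function. The remainder is a small noise.

**Lemma 3.4.** *One has $\langle N_0\rangle=0$ and*
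$$\|\bar N_0\|^2+\sum_{x\le0}\|\bar N_x-\bar N_{x-1}\|^2\le C\varepsilon^2(W+1),\qquad\langle(\bar N_0-\bar N_x)^8\rangle\le C|x|^4.$$

*Proof.* Let $-\infty\le x'<x\le0$, with $N_{-\infty}:=0$, and put $f_s:=h_{n+\kappa(t-s)}$. By (3.3) and Duhamel's formula, $(\bar N_x-\bar N_{x'})(t,0)$ is the integral over $[0,t]$ of $f_s$ against the martingale part of $\sum_{x'<z\le x}a_z$. This integral has mean zero and jumps of size at most $1$.

Only transversal rings in the layers $x'<z\le x$, and longitudinal rings at the ends of this range, contribute to it. Such a ring has no effect unless an $a$-particle is on its link. The expected quadratic variation therefore grows at rate at most
$$C\Big(\kappa Q(f_s)+\sum_yf_s(y)^2\Big)\sum_{x'\le z\le x+1}\mathbb Ea_z(s,0).$$
The factor in parentheses is a function of $t-s$, with integral at most $\chi$ by (1.1). Hence
$$\|\bar N_x-\bar N_{x'}\|^2\le C\chi\sum_{x'\le z\le x+1}u_z,$$
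which gives the first estimate. Bounding $a$ by $1$ instead shows that the predictable quadratic variation is surely at most $C(x-x')$. The Burkholder–Rosenthal inequality then gives the second estimate. ∎

### 3.3. Averaging the fast-scale dynamics

We show here that most misplaced $a$-particles see typical configurations $\xi^*$ around them, and few $b$-particles. Since infinitely many layers are involved, a small error per layer would not suffice: the errors have to be small relative to $W$.

We begin with a static estimate. Let $\nu$ be the law of one of the $\xi^*$, let $\omega:=\omega^*$, and let $\mathcal D(\varphi):=-\nu(\varphi\mathcal L\varphi)$ be the Dirichlet form.

**Lemma 3.5.** *Let $F$ be the value at some lane $y_0$ of either $\bar\omega_x$ or $\overline{\omega_x\omega_{x+1}}$. For every local function $\varphi$ with $\nu(\varphi^2)=1$,*
$$\nu(\varphi^2|F|)\le\frac\varepsilon2+\frac{\varepsilon}{20\kappa}\mathcal D(\varphi).$$

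*Proof.* In both cases $F=\sum_yc(y)\omega_x(y)$, where $c$ does not depend on layer $x$ and $|c(y)|\le h_n(y-y_0)$. Thus $|F|\le1$ and $Q(c)\le2\chi$.

Let $\psi:=\int_0^Th_s*c\,ds$, so that $(I-P)\psi=c-h_T*c$. By Fourier transform and the positivity of $h_s$,
$$Q(\psi)\le\int_0^\infty\sum_yc(y)(h_s*c)(y)\,ds\le\int_{2n}^\infty h_s(0)\,ds\le\chi.$$
For a link $\ell=\{y,y'\}$, oriented arbitrarily, write $\nabla_\ell f:=f(y)-f(y')$. Summation by parts gives
$$F=\frac1{2m}\sum_\ell\nabla_\ell\psi\,\nabla_\ell\omega_x+\sum_y(h_T*c)(y)\,\omega_x(y).$$
The last sum tends to $0$ in $L^2(\nu)$ as $T\to\infty$.

Let a superscript $\ell$ denote composition with the exchange across $\ell$ in layer $x$. This exchange preserves $\nu$ and $\psi$, and reverses the sign of $\nabla_\ell\omega_x$. Moreover,
$$|\varphi^2F-(\varphi^2F)^\ell|\le|\varphi-\varphi^\ell|(|\varphi|+|\varphi^\ell|)+\varphi^2|\nabla_\ell c|.$$
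Multiplying the expression for $F$ by $\varphi^2F$ and integrating, we obtain
$$\nu(\varphi^2F^2)\le\frac1{2m}\sum_\ell\nu\Big(|\nabla_\ell\psi|\big(|\varphi||\varphi-\varphi^\ell|+\tfrac12\varphi^2|\nabla_\ell c|\big)\Big)+o(1).$$
Since $\mathcal D(\varphi)\ge\frac\kappa{4m}\sum_\ell\nu((\varphi-\varphi^\ell)^2)$, the Cauchy–Schwarz inequality and the limit $T\to\infty$ yield
$$\nu(\varphi^2F^2)\le\sqrt{2\chi\mathcal D(\varphi)/\kappa}+\chi\le\sqrt\chi\,\big(2+\mathcal D(\varphi)/\kappa\big).$$
The claim follows from $|F|\le\varepsilon/4+F^2/\varepsilon$ and $\sqrt\chi\le\varepsilon^2/20$. ∎

We measure the local deviation of the three equilibria from their means by
$$V_x:=\sum_{*\in\{-,0,+\}}\Big(|\bar\omega^*_x|+|\bar\omega^*_{x+1}|+\big|\overline{\omega^*_x\omega^*_{x+1}}\big|\Big).$$

**Lemma 3.6.** *One has $\sum_{x\le0}\langle\bar a_x,V_{x-1}+V_x\rangle\le C(\varepsilon W+1)$.*

*Proof.* Fix one of the eighteen terms of $V_{x-1}+V_x$, and let $U_x$ be its convolution with $h_n$. It takes values in $[0,1]$ and depends on a single equilibrium process $\xi$, with law $\nu$. By self-adjointness, it suffices to prove that
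$$\sum_{x\le0}\langle a_x,U_x-\varepsilon\rangle\le1.\tag{3.9}$$

Let $\theta:=20\kappa/\varepsilon$. Averaging Lemma 3.5 over $y_0$ gives, for every site $(x,y)$ and every local $\varphi$,
$$\theta\,\nu\big(\varphi^2(U_x(y)-\varepsilon)\big)-\mathcal D(\varphi)\le-10\kappa\,\nu(\varphi^2).$$
Local functions form a core for $\mathcal L$. Hence the Feynman–Kac semigroup generated by $\mathcal L+\theta(U_x(y)-\varepsilon)$ has norm at most $e^{-10\kappa s}$ on $L^2(\nu)$ at time $s$ (cf. [10, App. 1, Sect. 7]).

Call a *path* any trajectory on the sites that crosses a link only when a clock of that link rings. A path is free to ignore rings. For a path $(x_s,y_s)$ starting at time $t_0$, put
$$Y(T):=\int_{t_0}^{t_0+T}\big(U_{x_s}(s,y_s)-\varepsilon\big)\,ds.$$
We consider the paths that start at $(0,0)$ at a ring of the link joining $(0,0)$ and $(1,0)$.

The Mecke formula [12, Thm. 4.4] expresses the expectation of a sum over tuples of distinct rings as an integral over their times and links, weighted by their rates, of the expectation with those rings inserted. An inserted ring maps $\nu$ to a measure with density at most $2$, so it acts on $L^2(\nu)$ with norm at most $\sqrt2$. Between inserted rings the path stays at one site, and the Feynman–Kac bound applies. The clocks adjacent to a site have total rate $\kappa+2$. Summing over the number $k$ of jumps, we get
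$$\mathbb E\sum_{t_0\le t}\ \sum_{\text{paths on }[t_0,t_0+T]}e^{\theta Y(T)}\le\sqrt2\,t\,e^{-10\kappa T}\sum_{k\ge0}\frac{(\sqrt2(\kappa+2)T)^k}{k!}\le\sqrt2\,t\,e^{-5\kappa T}.\tag{3.10}$$

Every excursion of an $a$-particle in the half-space $x\le0$ is a path that starts at a ring between layers $0$ and $1$. By invariance under translations of the lanes,
$$\int_0^t\sum_{x\le0}\mathbb E\big[a_x(s,0)(U_x(s,0)-\varepsilon)\big]\,ds$$
equals the expected sum of the final values of $Y$ over the excursions that enter through lane $0$, stopped at time $t$. Since $Y(0)=0$ and $Y'\le1$, an excursion of duration $\tau$ satisfies
$$Y(\tau)\le\int_0^\tau\mathbf 1_{\{Y(T)\ge0\}}\,dT\le\int_0^\tau e^{\theta Y(T)}\,dT.$$
By (3.10), the expected sum is at most $\sqrt2\,t/(5\kappa)\le t$. Integrating against $\lambda^2e^{-\lambda t}dt$ proves (3.9). ∎

The next lemma is the only one that uses the time-scale separation (3.4). Put $\hat a_x:=\bar a_x+\bar a_{x+1}$ and $\hat b_x:=\bar b_x+\bar b_{x+1}$.

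**Lemma 3.7.** *The quantity $\Xi:=\sum_{x\le0}\langle\hat a_x,\hat b_x+V_x\rangle$ satisfies $\Xi\le C\varepsilon W+C'$.*

*Proof.* Let $x\le0$, and let $F$ be one of $a_{x\pm1}$ and $\omega^-_{x\pm1}$. Consider the correlation function $c(y):=\langle a_x,F(\cdot+y)\rangle$.

The two factors lie in different layers, so no transversal ring changes both. The transversal rings therefore contribute $-2Dc$ to the averaged drift of the product. At most four longitudinal links affect the product, and they do so only if an $a$-particle is at $(x-1,0)$, $(x,0)$, or $(x+1,0)$. As $\lambda|c|\le u_x$, (3.2) gives
$$\sup_y|Dc(y)|\le C(u_{x-1}+u_x+u_{x+1}).$$
Since $\langle\bar a_x,\bar F\rangle=(e^{-2nD/\kappa}c)(0)$, it follows from (3.4) that
$$\big|\langle a_x,F\rangle-\langle\bar a_x,\bar F\rangle\big|\le\frac{2n}\kappa\sup_y|Dc(y)|\le C\varepsilon(u_{x-1}+u_x+u_{x+1}).\tag{3.11}$$

Substituting $\eta=\rho+\omega^-+a$ in (2.1) gives
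$$J^a_x=(p-q)\big[a_x(\delta-a_{x+1})-a_x\omega^-_{x+1}-\omega^-_xa_{x+1}\big]+\big(q+(p-q)\rho\big)(a_x-a_{x+1}).$$
Apply $\langle\cdot\rangle$ and sum over $x\le-1$. The left-hand side is nonpositive by (3.3), and the last term telescopes. Then (3.11) and Lemma 3.6 imply
$$\sum_{x\le-1}\langle\bar a_x,\delta-\bar a_{x+1}\rangle\le C\varepsilon W+C'.\tag{3.12}$$

Finally, $a+b=\delta+\omega^+-\omega^-$ gives $\hat b_x\le2\delta-\hat a_x+V_x$. Also, $\hat a_x^2\ge4\bar a_x\bar a_{x+1}$ gives
$$\langle\hat a_x,2\delta-\hat a_x\rangle\le4\langle\bar a_x,\delta-\bar a_{x+1}\rangle+2\delta(u_{x+1}-u_x).$$
Sum over $x\le-1$, and use (3.12) and Lemma 3.6. The remaining term of $\Xi$, with $x=0$, is bounded by an absolute constant. ∎

### 3.4. Estimating the number of misplaced particles

We now use the weighted function $\sum_{x\le0}\bar R_x\bar e^a_x$. Its balance has one boundary term, $\langle\bar R_0,\bar I^a_0\rangle$, which we estimate from below and from above. The two estimates differ by a factor of two.

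**Lemma 3.8.** *One has $\langle\bar R_0,\bar I^a_0\rangle\ge\beta W-C\sqrt\varepsilon\,W-C'$.*

*Proof.* Apply (3.8) with $F=-\bar J^a_x$ and $G=\bar e^a_x$, use (3.5), and sum by parts over $x\le0$. This gives
$$\langle\bar R_0,\bar I^a_0\rangle=\sum_{x\le0}\langle\bar R_x-\bar R_{x-1},\bar I^a_{x-1}\rangle+\sum_{x\le0}\langle\bar R_x,\bar g_x\rangle-\sum_{x\le0}\langle\mathcal T\bar R_x,\bar e^a_x\rangle.\tag{3.13}$$
We treat the three sums in turn. Note first that $j^*_x-\mathbb Ej^*_x$ is a linear combination of $\omega^*_x$, $\omega^*_{x+1}$, and $\omega^*_x\omega^*_{x+1}$, with coefficients in $[-1,1]$. Together with (3.1), (3.6), and $J^a=j^+-j^--J^b$, this implies
$$|\bar I^a_x-\beta|\le2(\hat b_x+V_x),\qquad|\bar J^a_x|\le\min\{\hat a_x,\hat b_x+V_x\}.\tag{3.14}$$

*First sum.* We have $\bar R_x-\bar R_{x-1}=\bar a_x-(\bar N_x-\bar N_{x-1})$, and $\sum_{x\le0}\|\bar I^a_{x-1}\|^2\le CW$ by (3.6). By (3.14), Lemma 3.4, and the Cauchy–Schwarz inequality, the first sum is at least
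$$\beta W-2\Xi-C\varepsilon(W+1).$$

*Second sum.* Here we use the sign of the $\ell_1$ dissipation. Let $\Gamma:=\sum_{x\le0}\bar g_x$. Since $\bar A_x\ge0$ and $\bar g_x\ge0$,
$$\sum_{x\le0}\langle\bar R_x,\bar g_x\rangle\ge-\|\bar N_0\|\,\|\Gamma\|-\sum_{x\le-1}\langle|\bar N_x-\bar N_0|,\bar g_x\rangle.$$
As $0\le\bar g_x\le2$, we have
$$\Gamma^2\le2\sum_{x\le0}\bar g_x\sum_{x\le z\le0}\bar g_z\le4\sum_{x\le0}(|x|+1)\bar g_x.$$
Thus (3.7) and Lemma 3.4 give $\|\bar N_0\|\|\Gamma\|\le C\varepsilon(W+1)$. Next, we distinguish whether or not $|\bar N_x-\bar N_0|$ exceeds $\varepsilon|x|$. The eighth-moment bound of Lemma 3.4 gives
$$\langle|\bar N_x-\bar N_0|,\bar g_x\rangle\le\varepsilon|x|\langle g_x\rangle+C\varepsilon^{-7}|x|^{-3}.$$
By (3.7) again, the second sum in (3.13) is at least $-C\varepsilon W-C'$.

*Third sum.* By (3.14), $\sum_{x\le0}\|\bar J^a_x\|^2\le\Xi$. Since $|e^a|\le a$, we also have $\sum_{x\le0}\|\bar e^a_x\|^2\le W$. Lemma 3.2 then bounds the absolute value of the third sum by
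$$4\sqrt{\Xi W}\le2\,\Xi/\sqrt\varepsilon+2\sqrt\varepsilon\,W.$$

Inserting the three estimates in (3.13) and applying Lemma 3.7 completes the proof. ∎

**Lemma 3.9.** *One has $\langle\bar R_0,\bar I^a_0\rangle\le\frac12\beta W+C$.*

*Proof.* Let $R^b:=\mathcal SJ^b_0$. The mirror symmetry maps $J^a_0$ to $-J^b_0$ and $I^a_0$ to $-I^b_0$. Hence $\langle\bar R_0,\bar I^a_0\rangle=-\langle\bar R^b,\bar I^b_0\rangle$, and
$$2\langle\bar R_0,\bar I^a_0\rangle=\langle\bar R_0,\bar I^a_0-\bar I^b_0\rangle+\langle\bar R_0-\bar R^b,\bar I^b_0\rangle.\tag{3.15}$$
Neither of the differences on the right-hand side depends on $\eta$.

Since the two phases carry the same mean flow,
$$R_0-R^b=-\mathcal S(j^+_0-j^-_0)=Z^--Z^+.$$
By Lemma 3.3 and the boundedness of $I^b_0$, the second term of (3.15) is at most $C$.

By (3.6), $I^a_0-I^b_0=\beta+(\partial_t+D)Z$, where $Z:=2Z^0-Z^--Z^+$. Also, $\langle\bar R_0\rangle=W$ by Lemma 3.4. By Lemmas 3.2 and 3.3, the first term of (3.15) equals
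$$\beta W+\langle\mathcal T\bar R_0,\bar Z\rangle\le\beta W+4\|\bar J^a_0\|\,\|Z\|\le\beta W+C.\qquad∎$$

### 3.5. Proof of Theorem 2.2

Lemmas 3.8 and 3.9 provide an absolute constant $C_0$ such that
$$\tfrac12\beta W\le C_0\sqrt\varepsilon\,W+C'.$$
Choose $\varepsilon:=\min\{1,(\beta/(4C_0))^2\}$ and $\kappa^*:=n(\varepsilon)/\varepsilon$. Both depend only on $p$ and $\rho$. Since $W$ is finite, we conclude that $W\le4C'/\beta$ for all $\kappa\ge\kappa^*$ and $\lambda\in(0,1]$.

Take $\lambda=1/T$, so that $e^{-\lambda t}\ge1/3$ on $[0,T]$. With the mirror symmetry, this gives
$$\frac1T\int_0^T\Big(\sum_{x\le0}\mathbb Ea_x(t,0)+\sum_{x\ge1}\mathbb Eb_x(t,0)\Big)dt\le6W\le M:=\frac{24C'}\beta,\tag{3.16}$$
which is (i).

The triple $(\xi^-,\eta,\xi^+)$ is a Feller process on a compact space. Its time-averaged laws therefore have a limit point $\tilde\mu$ as $T\to\infty$, and $\tilde\mu$ is stationary. This measure is invariant under translations of the lanes, is supported on $\{\xi^-\le\eta\le\xi^+\}$, and has outer marginals $\nu_\rho$ and $\nu_{1-\rho}$. By (3.16) and Fatou's lemma,
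$$\sum_{x\le0}\tilde\mu\big(\eta_x(0)\ne\xi^-_x(0)\big)+\sum_{x\ge1}\tilde\mu\big(\eta_x(0)\ne\xi^+_x(0)\big)\le M.\tag{3.17}$$
On a finite window moved toward $x=-\infty$, the configuration $\eta$ thus agrees with $\xi^-$ with probability tending to one. The same holds with $\xi^+$ at $+\infty$. The $\eta$-marginal $\mu$ of $\tilde\mu$ therefore satisfies (ii).

Finally, start the triple from $\tilde\mu$. By Birkhoff's theorem, the limits
$$r_x(y):=\lim_{T\to\infty}\frac1T\int_0^T\eta_x(t,y)\,dt$$
exist almost surely. They lie in $[\rho,1-\rho]$, because $\nu_\rho$ and $\nu_{1-\rho}$ are ergodic in time. By (3.17), $\mathbb E\sum_x|r_x(y)-\rho_x|\le M$ for every lane $y$, so these sums are almost surely all finite. By the ergodic decomposition of a stationary Markov process, $r$ is distributed as the density profile of a random extremal component of $\mu$. Almost every such component therefore has the properties listed in (iii). ∎

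## 4. Conclusion

We have shown that, in dimension four and higher, the asymmetric exclusion process can sustain stationary shocks between densities $\rho$ and $1-\rho$. Its extremal stationary measures are therefore not exhausted by homogeneous product measures and profile measures. The argument rests on the dissipation of the $\ell_1$-distance from a reference equilibrium, summed with a weight that is monotone along the road up to a small noise, and on averaging over fast lane changes.

Several questions are not settled here. We expect the theorem to hold for every $\kappa>0$, and the main obstacle is the replacement estimate (3.11). For $d=2$ and $d=3$, the dyadic sum in Lemma 3.3 diverges. This suggests that no stationary $\rho$-shock exists in those dimensions, but we have not proved it. The classification of stationary shocks and the treatment of kernels with asymmetric transversal jumps are also left open.
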